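# R-equivalence on reductive groups over complex function fields: an infinite reduced Whitehead group

Claude

*Autonomous unpublished manuscript*

**Introduction**

Let $F$ be a field of characteristic zero and $G$ a connected reductive group over $F$. An element $g\in G(F)$ is called R-trivial if there is a rational map $\gamma:\mathbb A^1_F\dashrightarrow G$, defined at $0$ and $1$, with $\gamma(0)=1$ and $\gamma(1)=g$. These elements form a normal subgroup, and the quotient is written $G(F)/R$. When $G=SL_1(A)$ for a central simple algebra $A$, this quotient is the reduced Whitehead group
$$SK_1(A)=\{a\in A^\times;\ \mathrm{Nrd}(a)=1\}/[A^\times,A^\times].$$

For a torus, $G(F)/R$ is finite in two situations, cf. [CTS], [CTGP]. In the *arithmetic case*, $F$ is finitely generated over $\mathbb Q$. In the *geometric case*, $F$ is finitely generated over an algebraically closed field, for instance $\mathbb C$. It is a well-known problem to decide whether this finiteness extends to all reductive groups, and in particular to $SK_1$; see the surveys [G2] and [G3]. Gille proved it over number fields [G1]. Colliot-Thélène, Gille and Parimala proved it in the geometric case when the transcendence degree is at most $2$ ([CTGP]; their restriction on factors of type $E_8$ is removed by [JHS]). Platonov constructed infinite groups $SK_1$ over other fields [Pl]. His examples are governed by R-equivalence on tori, so they do not bear on either case.

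In this article we settle the geometric case. The answer is negative.

**Theorem.** *Let $k$ be an algebraically closed field of characteristic zero.*

*(i) Let $E$ be the Fermat cubic curve over $k$, let $K=k(E^3)$, and let $\ell$ be a prime with $\ell\equiv1\pmod 3$. There is a central division algebra $A$ over $K(t)$, a tensor product of two cyclic algebras of degree $\ell$, such that $SK_1(A)$ is infinite.*

*(ii) Let $F$ be any finitely generated extension of $k$, of transcendence degree $n\geq3$. There is a connected reductive group $G$ over $F$ such that $G(F)/R$ is infinite. If $n\geq4$, one can take $G$ semisimple and simply connected.*

Together with [CTGP] and [JHS], this gives a complete answer for a finitely generated extension $F$ of $k$: *the groups $G(F)/R$ are finite for all connected reductive $G$ if and only if the transcendence degree of $F$ is at most $2$.* Part (i) also shows that the Whitehead group of the Kneser–Tits problem can be infinite over the function field of a complex fourfold, since for $SL_2(A)$ it equals $SK_1(A)$. The arithmetic case is not settled here.

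Here is an outline of the proof. Let $L/K$ be a cyclic extension of degree $\ell$ with generator $\sigma$, and let $Q$ be a central simple $K$-algebra of degree $\ell$. Put $A=Q\otimes_K(L(t)/K(t),\sigma,t)$. Every $\sigma$-invariant class of the form
$$(1)\qquad (\mu)\cup[Q]\in H^3(L,\mathbb Z/\ell),\qquad \mu\in L^\times,$$
gives an element of $SK_1(A)$. This element is non-trivial if the corestriction of (1) to $K$ is non-zero. So we need infinitely many such corestrictions, for a fixed $L$ and a fixed $Q$.

Schoen, building on work of Bloch and Esnault [BE], proved that $CH^2(E^3)/\ell$ is infinite [Sc]. This yields infinitely many unramified classes of degree $3$. The difficulty is to make them divisible by a single Brauer class, as (1) requires. For this we construct a Severi–Brauer scheme over $E^3$ on which infinitely many of Schoen's classes become divisible by $\ell$ (Proposition 3.3). This is the main new step. It uses a relation between the Chern classes of a projectively flat bundle, familiar from Mukai's work [M]. The extension $L/K$ comes from an isogeny, so $\sigma$ is a translation and acts trivially on cycles modulo $\ell$. The leading coefficient argument by which we detect elements of $SK_1(A)$ is classical, cf. [PY] and [E].

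Section 1 collects the results that we quote. In Section 2 we use complex multiplication to choose three isogenies of $E$. In Section 3, two of them define $Q$, the third defines $L$, and we produce the classes (1). Section 4 proves the theorem, and ends with a consequence for the local-global principle.

## 1. Cycles of codimension 2 and cohomology of degree 3

### 1.1 Notation

Throughout, $k$ is an algebraically closed field of characteristic zero and $\ell$ is a prime with $\ell\equiv 1\pmod 3$. In particular $\ell$ is odd. We fix a primitive $\ell$-th root of unity $\zeta\in k$ and use it to identify $\mu_\ell$ with $\mathbb Z/\ell$. For a $k$-scheme or a field extension of $k$, we write $H^i(-)$ for étale cohomology with coefficients in $\mathbb Z/\ell$. We often write $uv$ for $u\cup v$.

Let $V$ be a smooth projective connected variety over $k$. We write $cl$ for the cycle class maps. The groups $H^i(V)$ are finite. The Kummer sequence gives an exact sequence
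$$(1)\qquad 0\to \mathrm{Pic}(V)/\ell\xrightarrow{cl} H^2(V)\to \mathrm{Br}(V).$$
In particular $\mathrm{Pic}(V)/\ell$ is finite.

Cycles algebraically equivalent to zero form a divisible subgroup of the Chow group. Hence

(2) if $V$ is an abelian variety, translations act trivially on $CH^i(V)/\ell$.

### 1.2 Review of the results of Bloch and Ogus

Let $V$ be as above, and let $H^3_{nr}(V)\subset H^3(k(V))$ be the subgroup of unramified classes. By [BO], the coniveau spectral sequence gives an exact sequence
$$(1)\qquad H^3(V)\to H^3_{nr}(V)\xrightarrow{\ \delta_V\ } CH^2(V)/\ell\xrightarrow{cl} H^4(V).$$
Thus $\delta_V$ has finite kernel and finite cokernel.

The spectral sequence is compatible with flat pull-back and with the trace of a finite étale morphism, since both preserve the codimension of supports. For a dominant morphism $f:V'\to V$ of such varieties, we therefore have

(2) $\delta_{V'}\circ f^*=f^*\circ\delta_V$ if $f$ is flat;

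(3) $\delta_V\circ\mathrm{cor}_{k(V')/k(V)}=f_*\circ\delta_{V'}$ if $f$ is finite étale.

### 1.3 Review of the results of Merkurjev and Suslin

Let $F$ be a field containing $k$. Let $D$ be a central simple $F$-algebra of degree $\ell$, with class $[D]\in H^2(F)$ and Severi–Brauer variety $SB(D)$. Then

(1) for $\mu\in F^\times$, the class $(\mu)\cup[D]\in H^3(F)$ is zero if and only if $\mu\in\mathrm{Nrd}(D^\times)$;

(2) the kernel of $H^3(F)\to H^3(F(SB(D)))$ consists of the classes $(\mu)\cup[D]$ with $\mu\in F^\times$.

Assertion (1) is Theorem 12.2 of [MS]. For (2), see [Su] and [Pe].

Let $V$ be smooth and projective over $k$. By [MS], §18, the subgroup of $CH^2(V)$ killed by $\ell$ is finite. For a torsion abelian group $T$ with $T[\ell]$ finite, one has $|T/\ell|\leq|T[\ell]|$, as one sees on finite subgroups. Consequently

(3) the image of $CH^2(V)_{tors}$ in $CH^2(V)/\ell$ is finite.

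### 1.4 Review of Schoen's theorem

From now on, $E$ is the elliptic curve $x^3+y^3+z^3=0$ over $k$, with a flex as origin. Schoen proved [Sc] that

(1) the group $CH^2(E^3)/\ell$ is infinite.

It is enough to know this over $\overline{\mathbb Q}$, because Chow groups modulo $\ell$ do not change under extension of algebraically closed fields [L].

## 2. Curves on the cube of $E$

### 2.1 A lemma on trilinearity

Put $C=CH^2(E^3)/\ell$. Let $Z$ be a smooth projective connected curve and let $f_1,f_2,f_3:Z\to E$ be morphisms. We denote by $[f_1,f_2,f_3]\in C$ the class of $(f_1,f_2,f_3)_*[Z]$. These classes generate $C$.

Let $C_0\subset C$ be the subgroup generated by the curves on which one of the three coordinates is constant. By 1.1(2), it is the sum of the images of three copies of $\mathrm{Pic}(E^2)/\ell$. So $C_0$ is finite.

**Lemma.** *For fixed $Z$, the image of $[f_1,f_2,f_3]$ in $C/C_0$ is additive in each $f_i$.*

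Proof. We treat the first variable. For $f:Z\to E$, let $\Gamma_f\subset Z\times E$ be its graph. The divisor
$$\Gamma_{f+f'}-\Gamma_f-\Gamma_{f'}+\Gamma_0$$
is principal on the generic fibre of $Z\times E\to Z$. It is therefore linearly equivalent to a combination of fibres $\{z\}\times E$.

Push this relation forward by $(z,x)\mapsto(x,f_2(z),f_3(z))$. The graph $\Gamma_f$ goes to $[f,f_2,f_3]$. The graph $\Gamma_0$ and the fibres go into $C_0$. $\square$

### 2.2 Choice of three isogenies

**Lemma.** *There are isogenies $\pi_1,\pi_2,\pi_3:E\to E$ of degree $\ell$ such that $(\pi_1\times\pi_2\times\pi_3)_*C$ is infinite.*

Proof. The endomorphism ring of $E$ is the ring of Eisenstein integers. Since $\ell\equiv1\pmod3$, we have $\ell=\pi\bar\pi$, where $\pi$ and $\bar\pi$ are non-associate primes of this ring. Both are isogenies of degree $\ell$, and the integer $s=\pi+\bar\pi$ is prime to $\ell$.

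By Lemma 2.1, every $c\in C$ satisfies
$$s^3c\equiv\sum_{\pi_1,\pi_2,\pi_3\in\{\pi,\bar\pi\}}(\pi_1\times\pi_2\times\pi_3)_*c\pmod{C_0}.$$
So $C$ is the sum of $C_0$ and of the images of these eight operators. The group $C_0$ is finite, and $C$ is infinite by 1.4(1). Hence one of the eight images is infinite. $\square$

We fix such isogenies. To distinguish sources from targets, let $X''$, $X'$ and $X$ be three copies of $E^3$, and consider
$$X''\xrightarrow{\ \varphi=\pi_1\times\pi_2\times 1\ }X'\xrightarrow{\ \psi=1\times1\times\pi_3\ }X.$$
Put $W=\varphi_*(CH^2(X'')/\ell)\subset CH^2(X')/\ell$. The lemma says that

(1) $\psi_*W$ is infinite.

## 3. Passage to a Severi–Brauer scheme

### 3.1 Cyclic Azumaya algebras

Let $V$ be a smooth projective connected variety over $k$. The exact sequence $1\to\mu_\ell\to SL_\ell\to PGL_\ell\to1$ gives a map
$$\partial:H^1(V,PGL_\ell)\to H^2(V).$$
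Its source classifies Azumaya algebras of degree $\ell$. The image of $\partial(\mathcal A)$ in $\mathrm{Br}(V)$ is the Brauer class of $\mathcal A$. If $\mathcal E$ is a vector bundle of rank $\ell$, the presentation $GL_\ell=(SL_\ell\times\mathbb G_m)/\mu_\ell$ gives
$$(1)\qquad\partial(\mathcal End(\mathcal E))=\pm\, cl(\det\mathcal E).$$
The signs in this subsection depend on conventions and will play no role.

Let $I=\mathrm{diag}(1,\zeta,\dots,\zeta^{\ell-1})$ and let $J$ be the matrix of the cyclic shift of the coordinates. Since $\ell$ is odd, both lie in $SL_\ell(k)$. They satisfy $I^\ell=J^\ell=1$ and $JI=\zeta^{\pm1}IJ$. So $(i,j)\mapsto I^iJ^j$ defines a homomorphism $(\mathbb Z/\ell)^2\to PGL_\ell$.

A pair $u,v\in H^1(V)$ is a $(\mathbb Z/\ell)^2$-torsor. Through this homomorphism it defines an Azumaya algebra $\mathcal A(u,v)$ of degree $\ell$, whose generic fibre is a cyclic algebra. The algebra $\mathcal A(u,v)$ becomes the trivial matrix algebra on the torsor. The section $(i,j)\mapsto I^iJ^j$ has the cocycle $((i,j),(i',j'))\mapsto\pm ji'$, so that
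$$(2)\qquad\partial(\mathcal A(u,v))=\pm\, u\cup v.$$

### 3.2 A lemma on the square of a divisor

**Lemma.** *Let $V$ be as in 3.1 and let $\Theta\in\mathrm{Pic}(V)$. Suppose that $cl(\Theta)=u\cup v$ for some $u,v\in H^1(V)$. Then*
$$\Theta^2\in\ell\, CH^2(V)+CH^2(V)_{tors}.$$

Proof. By 1.1(1) and 3.1(2), the Brauer class of $\mathcal A(u,v)$ is zero. So $\mathcal A(u,v)\simeq\mathcal End(\mathcal E)$ for a vector bundle $\mathcal E$ of rank $\ell$. By 3.1(1), 3.1(2) and the injectivity in 1.1(1), we have $c_1(\mathcal E)\equiv\pm\Theta$ modulo $\ell\,\mathrm{Pic}(V)$.

The bundle $\mathcal End(\mathcal E)$ becomes trivial on a finite étale cover of degree $\ell^2$. Its second Chern class is therefore killed by $\ell^2$. On the other hand,
$$c_2(\mathcal End(\mathcal E))=2\ell\, c_2(\mathcal E)-(\ell-1)c_1(\mathcal E)^2\equiv\Theta^2\pmod{\ell\, CH^2(V)}.\qquad\square$$

### 3.3 Cycles which become divisible

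For $i=1,2$, choose a generator of the kernel of $\pi_i$. Then $\pi_i:E\to E$ is a connected $\mathbb Z/\ell$-torsor. Its class $a_i\in H^1(E)$ is non-zero and satisfies $\pi_i^*a_i=0$.

Put $S=E\times E$, and pull $a_i$ back to $S$ by the $i$-th projection. Let $P\to S$ be the Severi–Brauer scheme of $\mathcal A(a_1,a_2)$. Put $Y=P\times E$. This is a smooth projective connected variety, with a smooth morphism
$$p:Y\to S\times E=X'.$$

**Proposition.** *The subgroup $p^*W$ of $CH^2(Y)/\ell$ is finite.*

Proof. Let $B\subset CH^2(Y)/\ell$ be the subgroup generated by the images of the torsion classes and of the products of two divisor classes. It is finite, by 1.3(3) and the finiteness of $\mathrm{Pic}(Y)/\ell$. We shall prove that $p^*W\subset B$.

The group $W$ is generated by the classes
$$w=[g_1,g_2,f_3],\qquad g_1=\pi_1\circ f_1,\quad g_2=\pi_2\circ f_2,$$
where $Z$ is a smooth projective connected curve and $f_1,f_2,f_3:Z\to E$ are morphisms. Fix such a class. We work on $V=Z\times P$. For $i=1,2$, there is a smooth morphism
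$$r_i:V\to Z\times S\to Z\times E,$$
given by the $i$-th projection of $S$. We keep the same name for a class and for its pull-back to $V$.

Let $\Gamma_i\subset Z\times E$ be the graph of $g_i$. We regard it as a divisor on $V$ through $r_i$. Since $a_i\neq0$, there is $e_i\in H^1(E)$ such that $a_ie_i$ is the class of the origin of $E$. Put $b_i=g_i^*e_i\in H^1(Z)$. We claim that
$$(1)\qquad cl(\Gamma_i)=a_ie_i+b_ia_i.$$
Indeed, $\Gamma_i$ is the inverse image of the origin under $m_i:Z\times E\to E$, $(z,x)\mapsto x-g_i(z)$. For every $e\in H^1(E)$ we have $m_i^*e=e-g_i^*e$. Moreover $g_i^*a_i=f_i^*\pi_i^*a_i=0$. Hence $cl(\Gamma_i)=a_i(e_i-b_i)$, which is (1).

The Brauer class of $\mathcal A(a_1,a_2)$ vanishes on $P$. By 1.1(1) and 3.1(2), the class $a_1a_2$ is therefore the class of a divisor on $P$. So are $a_1e_1$ and $a_2e_2$. Choose $h\in\mathrm{Pic}(P)$ such that
$$cl(h)=a_1a_2-a_1e_1-a_2e_2.$$
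Since $Z$ is a curve over $k$, we can also choose $\eta\in\mathrm{Pic}(Z)$ with $cl(\eta)=b_1b_2$. Define
$$\Theta=\Gamma_1+\Gamma_2+\eta+h\in\mathrm{Pic}(V).$$
By (1), and because classes of degree $1$ anticommute,
$$cl(\Theta)=a_1a_2+b_1a_1+b_2a_2+b_1b_2=(a_1+b_2)\cup(a_2-b_1).$$
Lemma 3.2 now gives
$$(2)\qquad\Theta^2\in\ell\, CH^2(V)+CH^2(V)_{tors}.$$

Next we show that

(3) $\Theta^2-2\Gamma_1\Gamma_2$ is a sum of products $\alpha\cdot\beta$, where $\alpha\in\mathrm{Pic}(V)$ and $\beta$ comes from $\mathrm{Pic}(P)$.

Since $\eta^2=0$, we have
$$\Theta^2-2\Gamma_1\Gamma_2=(2\Gamma_1+2\Gamma_2+2\eta+h)\cdot h+\sum_{i=1,2}(\Gamma_i^2+2\eta\,\Gamma_i).$$
The first term has the required form. The term of index $i$ is the pull-back by $r_i$ of a zero-cycle class on the surface $Z\times E$. A point $(z,x)$ of this surface is the product of the divisors $\{z\}\times E$ and $Z\times\{x\}$. The pull-back of the second divisor comes from $P$. This proves (3).

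Consider the proper morphism
$$j:V=Z\times P\to Y=P\times E,\qquad (z,y)\mapsto(y,f_3(z)).$$
The two varieties have the same dimension, so $j_*$ preserves codimension. The projection $V\to P$ factors through $j$. By the projection formula, $j_*$ sends each product in (3) to a product of two divisor classes on $Y$. It also sends torsion classes to torsion classes. By (2) and (3), the class of $2j_*(\Gamma_1\Gamma_2)$ modulo $\ell$ belongs to $B$.

It remains to identify $j_*(\Gamma_1\Gamma_2)$. On $Z\times S$, the divisors defined by $\Gamma_1$ and $\Gamma_2$ meet transversally along the graph of $(g_1,g_2)$. The morphism $Z\times S\to S\times E$, $(z,x)\mapsto(x,f_3(z))$, pushes this graph forward to the cycle $(g_1,g_2,f_3)_*[Z]$. The square
$$\begin{array}{ccc}Z\times P&\xrightarrow{\ j\ }&P\times E\\ \downarrow&&\downarrow p\\ Z\times S&\longrightarrow&S\times E\end{array}$$
is cartesian, with flat vertical arrows. Hence $j_*(\Gamma_1\Gamma_2)=p^*w$ in $CH^2(Y)/\ell$. Since $\ell$ is odd, we obtain $p^*w\in B$. $\square$

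### 3.4 Unramified symbols

Put $K=k(X)$ and $L=k(X')$. Through $\psi$, the field $L$ is a cyclic extension of $K$ of degree $\ell$. Its Galois group is generated by an automorphism $\sigma$ induced by a translation of $X'$.

The morphism $\psi$ commutes with the projections to $S$, so $k(S)\subset K\subset L$. Let $Q$ be the cyclic $K$-algebra obtained from the generic fibre of $\mathcal A(a_1,a_2)$, and put $D=Q\otimes_KL$. The generic fibre of $p$ is $SB(D)$.

**Proposition.** *There is a subgroup $\Xi\subset H^3_{nr}(X')$ with the following properties:*

*(i) every element of $\Xi$ has the form $(\mu)\cup[D]$ with $\mu\in L^\times$;*

*(ii) $\sigma$ acts trivially on $\Xi$;*

*(iii) $\mathrm{cor}_{L/K}(\Xi)$ is infinite.*

Proof. Put $\Xi_0=\delta_{X'}^{-1}(W)$. By 1.2(2), we have $\delta_Y(p^*\Xi_0)\subset p^*W$. This last group is finite by Proposition 3.3, and $\delta_Y$ has finite kernel. Hence $p^*\Xi_0$ is finite.

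By 1.1(2) and 1.2(2), the group $(\sigma-1)\Xi_0$ lies in the kernel of $\delta_{X'}$. It is therefore finite as well. It follows that
$$\Xi=\{\xi\in\Xi_0;\ p^*\xi=0,\ \sigma\xi=\xi\}$$
has finite index in $\Xi_0$. It satisfies (ii) by definition, and (i) by 1.3(2).

Since $\delta_{X'}$ has finite cokernel, $\delta_{X'}(\Xi)$ has finite index in $W$. By 1.2(3), the group
$$\delta_X(\mathrm{cor}_{L/K}(\Xi))=\psi_*\delta_{X'}(\Xi)$$
has finite index in $\psi_*W$. The latter is infinite by 2.2(1). This proves (iii). $\square$

In particular $[D]\neq0$. As its degree is prime, $D$ is a division algebra.

## 4. Proof of the theorem

### 4.1 Definition of the algebra $A$ and of the group $G$

Let $\sigma$ act on $D=Q\otimes_KL$ through the second factor. Put
$$A=Q\otimes_K(L(t)/K(t),\sigma,t).$$
This is a central simple algebra of degree $\ell^2$ over $K(t)$, and a tensor product of two cyclic algebras of degree $\ell$. It contains the twisted polynomial ring $D[\tau;\sigma]$, in which $\tau d=\sigma(d)\tau$ for $d\in D$, and $\tau^\ell=t$.

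The algebra $A$ is obtained from this ring by inverting the non-zero elements of the central subring $K[t]$. Since $D$ is a division algebra, $D[\tau;\sigma]$ has no zero divisors. So $A$ has none, and $A$ is a division algebra.

Let $G$ be the kernel of the homomorphism of $K$-groups
$$N_{L/K}\circ\mathrm{Nrd}_D:\mathrm{Res}_{L/K}(GL_1(D))\to\mathbb G_m.$$
It is an extension of the norm one torus of $L/K$ by $\mathrm{Res}_{L/K}(SL_1(D))$. It is therefore connected and reductive.

The subalgebra $D\otimes_KK(t)$ is the centraliser of $L(t)$ in $A$. On this subalgebra, $\mathrm{Nrd}_A=N_{L/K}\circ\mathrm{Nrd}_D$. We obtain an embedding $G_{K(t)}\to SL_1(A)$.

We use the following theorem of Voskresenskii ([V], §18.2):

(1) for every central simple algebra $A'$ over a field $F$ of characteristic zero, $SL_1(A')(F)/R=SK_1(A')$.

For every extension $F$ of $K$, the embedding above thus induces a homomorphism
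$$(2)\qquad G(F)/R\to SK_1(A\otimes_{K(t)}F(t)),$$
which is functorial in $F$.

### 4.2 The leading coefficient

**Proposition.** *The homomorphism $G(K)/R\to SK_1(A)$ has infinite image.*

Proof. Put $N=\mathrm{Nrd}(D^\times)\subset L^\times$. This subgroup is stable under $\sigma$. Let
$$\bar N=N/\{\sigma(\nu)\nu^{-1};\ \nu\in N\}.$$
For a non-zero $x\in D[\tau;\sigma]$, let $c(x)\in D^\times$ be its leading coefficient. We have
$$c(xy)=c(x)\,\sigma^{\deg x}(c(y)).$$
The map $x\mapsto\mathrm{Nrd}_D(c(x))\in\bar N$ is therefore multiplicative. It extends to a homomorphism $A^\times\to\bar N$. Since $\bar N$ is abelian, we deduce a homomorphism
$$\rho:SK_1(A)\to\bar N.$$
It sends the image of an element $d\in G(K)\subset D^\times$ to the class of $\mathrm{Nrd}_D(d)$.

Introduce the group
$$U=\{\mu\in L^\times;\ \sigma(\mu)\mu^{-1}\in N\}$$
and the homomorphism $\theta:U\to\bar N$, $\mu\mapsto\sigma(\mu)\mu^{-1}$. We have

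(1) $\theta(U)$ is contained in the image of $G(K)$ under $\rho$.

Indeed, for $\mu\in U$, choose $d\in D^\times$ with $\mathrm{Nrd}_D(d)=\sigma(\mu)\mu^{-1}$. The norm of this element from $L$ to $K$ is $1$, so $d\in G(K)$.

Now consider the homomorphism
$$\kappa:U\to H^3(K),\qquad\mu\mapsto\mathrm{cor}_{L/K}((\mu)\cup[D]).$$
We claim that

(2) the kernel of $\theta$ is contained in that of $\kappa$.

Suppose that $\sigma(\mu)\mu^{-1}=\sigma(\nu)\nu^{-1}$ with $\nu\in N$. Then $\mu=\lambda\nu$ with $\lambda\in K^\times$. By 1.3(1), we have $(\mu)\cup[D]=(\lambda)\cup[D]$. This class is the restriction of $(\lambda)\cup[Q]\in H^3(K)$. Its corestriction is $\ell\,(\lambda)\cup[Q]=0$, which proves (2).

Finally, let $\xi\in\Xi$. By Proposition 3.4(i), we can write $\xi=(\mu)\cup[D]$. Both $\xi$ and $[D]$ are fixed by $\sigma$, so $(\sigma(\mu)\mu^{-1})\cup[D]=0$. By 1.3(1), this means that $\mu\in U$.

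Thus $\kappa(U)$ contains $\mathrm{cor}_{L/K}(\Xi)$, which is infinite by Proposition 3.4(iii). By (2), the group $\theta(U)$ is infinite. The proposition follows from (1). $\square$

This proves part (i) of the theorem.

### 4.3 Change of field

Call a field extension *admissible* if it is a finite extension, of degree prime to $\ell$, of a finitely generated purely transcendental extension. The following lemma is standard.

**Lemma.** *If $F'/K(t)$ is admissible, the map $SK_1(A)\to SK_1(A\otimes_{K(t)}F')$ is injective.*

Proof. We treat the two steps of the extension separately.

Suppose that a rational point of an algebraic group over an infinite field becomes R-trivial over a purely transcendental extension. Specialising the variables to general values in the ground field shows that the point was already R-trivial. By 4.1(1), this settles the purely transcendental step.

For a finite extension of degree $m$, the composite of restriction and transfer on $K_1$ of a central simple algebra is multiplication by $m$. Applied to a splitting field of degree dividing $\ell^2$, this shows that the groups $SK_1$ in question are killed by $\ell^2$. Applied to an extension of degree prime to $\ell$, it then gives the injectivity. $\square$

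### 4.4 Proof of part (ii) of the theorem

Let $x_1,\dots,x_n$ be a transcendence basis of $F$ over $k$, with $n\geq3$, and put $F_0=k(x_1,\dots,x_n)$. Choose a prime $\ell\equiv1\pmod3$ which does not divide $[F:F_0]$. We carry out the preceding constructions for this prime.

Identify $x_1,x_2,x_3$ with a transcendence basis of $K$ over $k$. Then $K_n=K(x_4,\dots,x_n)$ is a finite extension of $F_0$. The étale $K_n$-algebra $F\otimes_{F_0}K_n$ has degree prime to $\ell$. So one of its field factors $F'$ has degree prime to $\ell$ over $K_n$. The field $F'$ is finite over $F$ and admissible over $K$.

The extension $F'(t)/K(t)$ is admissible. By Proposition 4.2 and Lemma 4.3, the image of $G(K)$ in $SK_1(A\otimes_{K(t)}F'(t))$ is infinite. By 4.1(2), this map factors through $G(F')/R$. Hence $G(F')/R$ is infinite.

Put $G'=\mathrm{Res}_{F'/F}(G_{F'})$. This is a connected reductive group over $F$, and $G'(F)=G(F')$. An R-trivial element of $G'(F)$ is R-trivial in $G(F')$. So $G'(F)/R$ is infinite.

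Suppose now that $n\geq4$, and embed $K(t)$ in $F'$ by $t\mapsto x_4$. Then $F'/K(t)$ is admissible, so $SK_1(A\otimes_{K(t)}F')$ is infinite. The group
$$G''=\mathrm{Res}_{F'/F}\big(SL_1(A\otimes_{K(t)}F')\big)$$
is semisimple and simply connected. By 4.1(1) and the same argument as above, $G''(F)/R$ is infinite. $\square$

### 4.5 A complement on the local-global principle

Over the function field of a variety over $k$, the global-to-local map in the Galois cohomology of a reductive group has been expected to have finite fibres; see the discussion of the geometric setting in [R]. Proposition 3.4 shows that this also fails in dimension $3$.

**Corollary.** *Let $v$ run over the discrete valuations of $L=k(E^3)$ which are trivial on $k$, and let $L_v$ be the completions. The kernel of*
$$H^1(L,SL_1(D))\to\prod_vH^1(L_v,SL_1(D))$$
*is infinite.*

Proof. For every extension $F$ of $L$, we have $H^1(F,SL_1(D))=F^\times/\mathrm{Nrd}((D\otimes_LF)^\times)$. By 1.3(1), the map $\mu\mapsto(\mu)\cup[D]$ embeds this group in $H^3(F)$. For $F=L$, the image contains the infinite group $\Xi$.

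An element of $\Xi$ is unramified at $v$, so its image in $H^3(L_v)$ comes from $H^3$ of the residue field. That field has transcendence degree at most $2$ over $k$, hence cohomological dimension at most $2$. The image is therefore zero. $\square$

**Bibliography**

[BE] S. Bloch, H. Esnault: *The coniveau filtration and non-divisibility for algebraic cycles*, Math. Ann. 304 (1996)

[BO] S. Bloch, A. Ogus: *Gersten's conjecture and the homology of schemes*, Ann. Sci. ENS 7 (1974)

[CTGP] J.-L. Colliot-Thélène, P. Gille, R. Parimala: *Arithmetic of linear algebraic groups over two-dimensional geometric fields*, Duke Math. J. 121 (2004)

[CTS] J.-L. Colliot-Thélène, J.-J. Sansuc: *La R-équivalence sur les tores*, Ann. Sci. ENS 10 (1977)

[E] Yu. L. Ershov: *Henselian valuations of division rings and the group $SK_1$*, Mat. Sbornik 117 (1982)

[G1] P. Gille: *La R-équivalence sur les groupes algébriques réductifs définis sur un corps global*, Publ. Math. IHÉS 86 (1997)

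[G2] P. Gille: *Le problème de Kneser–Tits*, Séminaire Bourbaki, exposé 983, Astérisque 326 (2009)

[G3] P. Gille: *Lectures on R-equivalence on linear algebraic groups*, lecture notes

[JHS] A. J. de Jong, X. He, J. Starr: *Families of rationally simply connected varieties over surfaces and torsors for semisimple groups*, Publ. Math. IHÉS 114 (2011)

[L] F. Lecomte: *Rigidité des groupes de Chow*, Duke Math. J. 53 (1986)

[M] S. Mukai: *Semi-homogeneous vector bundles on an abelian variety*, J. Math. Kyoto Univ. 18 (1978)

[MS] A. S. Merkurjev, A. A. Suslin: *K-cohomology of Severi–Brauer varieties and the norm residue homomorphism*, Izv. Akad. Nauk SSSR 46 (1982)

[Pe] E. Peyre: *Products of Severi–Brauer varieties and Galois cohomology*, Proc. Sympos. Pure Math. 58.2 (1995)

[Pl] V. P. Platonov: *The infinitude of the reduced Whitehead group in the Tannaka–Artin problem*, Mat. Sbornik 100 (1976)

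[PY] V. P. Platonov, V. I. Yanchevskii: *$SK_1$ for division rings of noncommutative rational functions*, Dokl. Akad. Nauk SSSR 249 (1979)

[R] I. A. Rapinchuk: *Simple algebraic groups with good reduction, the genus problem, and unramified cohomology*, arXiv:2611.11631 (2026)

[Sc] C. Schoen: *Complex varieties for which the Chow group mod n is not finite*, J. Algebraic Geom. 11 (2002)

[Su] A. A. Suslin: *Algebraic K-theory and the norm residue homomorphism*, J. Soviet Math. 30 (1985)

[V] V. E. Voskresenskii: *Algebraic groups and their birational invariants*, Transl. Math. Monographs 179, AMS (1998)
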